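\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\be}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\CL}[1]{\lceil #1\rceil}
\newcommand{\FL}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\lev}{lev}

\title{Parity edge-colorings of trees\\ and the Bhatt--Ipsen conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a tree $T$, let $p(T)$ be the least number of colors in an edge-coloring
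such that every nontrivial path has an odd number of edges of some color.
Equivalently, $p(T)$ is the least dimension of a hypercube containing $T$.
Bhatt and Ipsen conjectured in 1985 that $p(T)\le\CL{\log_2 n}+1$ for every
$n$-vertex tree with maximum degree at most $3$.

We prove that a tree with maximum degree at most $4$ is a subgraph of the
hypercube $Q_D$ whenever each partite set has at most $(1-o(1))2^{D-1}$
vertices. This is an asymptotic form of a conjecture of Havel, and it fails
for maximum degree $5$. The theorem and its proof have three consequences.
(1)~The Bhatt--Ipsen conjecture holds for all sufficiently large $n$, even
for maximum degree $4$.
(2)~Trees with maximum degree at most $4$ and at most $(1-o(1))2^D$ vertices
embed in $Q_D$ with dilation $2$.
(3)~For each fixed $\Delta$, we obtain the asymptotic maximum of $p(T)$ over
$n$-vertex trees with maximum degree at most $\Delta$.
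\end{abstract}

\section{Introduction}

The \emph{hypercube} $Q_d$ has vertex set $\FF_2^d$, with two vectors
adjacent when their sum is one of the unit vectors $\be_1,\dots,\be_d$.
An \emph{embedding} of a graph in $Q_d$ is an injective map on its vertices
that preserves adjacency. An embedding gives each edge a color, namely the
coordinate in which the images of its ends differ. Every nontrivial path then
has an odd number of edges of some color. Colorings with this property are
the \emph{parity edge-colorings} of Bunde, Milans, West, and Wu~\cite{BMWW},
and $p(G)$ denotes the fewest colors in such a coloring of $G$. The coloring
is \emph{strong} if the same property holds for all walks with distinct ends.

By a theorem of Havel and Mor\'avek~\cite{HM}, a tree $T$ embeds in $Q_d$
exactly when $p(T)\le d$. Hence $p(T)\ge\CL{\lg n}$ when $T$ has $n$
vertices, where $\lg$ is the binary logarithm. Two conjectures from the 1980s
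assert that this bound is nearly exact for \emph{binary trees}, meaning trees
with maximum degree at most $3$.

\begin{conjecture}[Havel~\cite{Hav}]\label{conj:havel}
A binary tree whose partite sets both have size $2^{D-1}$ is a spanning tree
of $Q_D$.
\end{conjecture}

\begin{conjecture}[Bhatt and Ipsen~\cite{BI}]\label{conj:BI}
Every $n$-vertex binary tree $T$ satisfies $p(T)\le\CL{\lg n}+1$.
\end{conjecture}

The extra dimension in Conjecture~\ref{conj:BI} is needed for complete binary
trees, whose partite sets are unbalanced. Special families have been settled;
for example, Havel and Liebl~\cite{HL} proved Conjecture~\ref{conj:havel} for
caterpillars. The best earlier general bound known to us is due to
Wagner~\cite{Wag}, who embedded every $n$-vertex binary tree in a hypercube
with $O(n\log n)$ vertices. That is, $p(T)\le\lg n+\lg\lg n+O(1)$.

More is known when edges may be stretched. An injective map into $Q_d$ has
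\emph{dilation} at most $k$ if adjacent vertices are sent to vertices at
distance at most $k$. Bhatt, Chung, Leighton, and Rosenberg~\cite{BCLR}
achieved bounded dilation in a hypercube with $O(n)$ vertices, and Monien and
Sudborough~\cite{MS} reduced the dilation to $3$.

Our main result proves Conjecture~\ref{conj:havel} asymptotically, for a
larger class of trees.

\begin{theorem}\label{main}
For every $\eps>0$ there exists $D_0$ such that the following holds for
$D\ge D_0$. If $T$ is a tree with maximum degree at most $4$ whose partite
sets each have size at most $(1-\eps)2^{D-1}$, then $T$ is a subgraph of
$Q_D$.
\end{theorem}

This settles Conjecture~\ref{conj:BI} for all but finitely many trees.

\begin{corollary}\label{cor:BI}
For sufficiently large $n$, every $n$-vertex tree $T$ with maximum degree at
most $4$ satisfies $\CL{\lg n}\le p(T)\le\CL{\lg n}+1$.
\end{corollary}
\begin{proof}
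Each partite set meets all $n-1$ edges and so has at least $(n-1)/4$
vertices. Thus each has at most $(3n+1)/4$ vertices. Apply
Theorem~\ref{main} with $\eps=1/5$ and $D=\CL{\lg n}+1$.
\end{proof}

In particular, the complete ternary tree of height $h$ needs dimension
$h\lg3+O(1)$. For this tree Bezrukov~\cite{Bez} proved the upper bound
$(5/3+o(1))h$.

Bhatt and Ipsen also conjectured that dilation $2$ suffices to place an
$n$-vertex binary tree in $Q_{\CL{\lg n}}$. We obtain this for large $n$ that
are not just below or equal to a power of $2$.

\begin{corollary}\label{cor:dilation}
For fixed $\eps>0$ and large $D$, every tree with maximum degree at most $4$
and $n\le(1-\eps)2^D$ vertices maps injectively into $Q_D$ with dilation at
most $2$. Only $O(\sqrt n)$ edges are stretched.
\end{corollary}
\begin{proof}
Delete $O(\sqrt n)$ edges to leave components with at most $\CL{\sqrt n}$
vertices, as in the first step of the proof of Lemma~\ref{lem:decomp} below.
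Properly $2$-color the components one at a time, keeping the sizes of the two
classes within $\CL{\sqrt n}$ of each other. Restore the deleted edges,
subdividing those whose ends have the same color. The new tree has partite
sets of size $n/2+O(\sqrt n)$, so Theorem~\ref{main} applies to it.
\end{proof}

The degree bound in Theorem~\ref{main} is best possible.

\begin{proposition}
For $h\ge2$ and $D=2h+2$, the complete $4$-ary tree of height $h$ is not a
subgraph of $Q_D$, although its partite sets have size less than
$\frac8{15}2^{D-1}$.
\end{proposition}
\begin{proof}
The larger partite set has size $4^h+4^{h-2}+\cdots$, which is strictly
between $2^{D-2}$ and $\frac8{15}2^{D-1}$. An embedding that sends the root
to $0$ sends this set to vectors whose weights are less than $D/2$ and have
a common parity. By complementation, there are at most $2^{D-2}$ such vectors.
\end{proof}

For larger degrees, the volume of Hamming balls gives the correct answer to
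first order. Let $H$ be the binary entropy function. The ratio
$H(\alpha)/\alpha$ decreases from $\infty$ to $2$ on $(0,1/2]$, so for $t\ge4$
there is a unique $\alpha_t\in(0,1/2]$ with $H(\alpha_t)=\alpha_t\lg t$.

\begin{theorem}\label{alldeg}
For fixed $t\ge4$, the maximum of $p(T)$ over $n$-vertex trees with maximum
degree at most $t+1$ is $(1+o(1))\lg n/H(\alpha_t)$.
\end{theorem}

Our starting point is the work of Bradshaw, Norin, and West~\cite{BNW}.
An injective labeling $\psi$ of the vertices by binary vectors defines a
\emph{canonical edge-coloring}, in which $uv$ receives $\psi(u)+\psi(v)$.
They showed that every strong parity edge-coloring of a connected graph
refines a canonical one, by attaching pairwise disjoint cosets of one subspace
to the vertices, and they used the cosets to prove lower bounds. We use the
correspondence in the opposite direction. We label a forest of bounded size by
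most of the vectors in a small space and refine the canonical coloring. The
cosets then provide disjoint copies of the forest that fill most of the
hypercube (Section~\ref{sec:cosets}).

These copies accommodate all of $T$ except a sparse skeleton, which must be
embedded and spread evenly. We do this in Sections~\ref{sec:random}
and~\ref{sec:skeleton} by a random walk along the tree that becomes nearly
uniform on cosets of increasing dimension. Such walks were used by Bhatt and
Cai~\cite{BC} and by Leighton, Newman, Ranade, and Schwabe~\cite{LNRS} to
obtain maps with small load, and the idea of cycling through the coordinates
comes from that line of work. To make the map injective, we let some edges
choose their colors so as to avoid collisions, and we cancel these colors
farther down the tree. Each position then involves only boundedly many biased
choices. In Section~\ref{sec:spanning}, Hall's Theorem joins the skeleton to
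the small trees.

We do not prove the exact form of Conjecture~\ref{conj:havel}, and our
argument says nothing about Conjecture~\ref{conj:BI} for small $n$. Since
$H(\alpha_4)=1$, Theorem~\ref{alldeg} also leaves a borderline case.

\begin{question}
Is $p(T)\le\lg n+O(1)$ for all $n$-vertex trees with maximum degree $5$?
\end{question}

\section{Packing small trees by cosets}\label{sec:cosets}

A rooted tree is \emph{$t$-ary} if each vertex has at most $t$ children.
A tree with maximum degree at most $t+1$ is $t$-ary when rooted at a leaf.
A vertex counts as its own ancestor and descendant. The \emph{parity} of a
vector is the parity of its weight, and $N(x)$ is the neighborhood of $x$ in
$Q_d$.

We write the vertices of $Q_{d+b}$ as pairs in $\FF_2^d\times\FF_2^b$ and
call the second entry the \emph{layer}. Let $N=2^{s-1}\le d$. Fix a linear map
$\pi\colon\FF_2^d\to\FF_2^s$ that sends the unit vectors to odd vectors, using
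each of the $N$ odd vectors $\FL{d/N}$ or $\CL{d/N}$ times. This map is
surjective and preserves parity. Its fibers are cosets of size $2^{d-1}/N$,
and
\begin{equation}\label{eq:cosetdeg}
\text{each vertex of $Q_d$ has $\FL{d/N}$ or $\CL{d/N}$ neighbors in each
fiber of the opposite parity.}
\end{equation}

\begin{definition}
An \emph{admissible labeling} of a forest $G$ is an injective map
$(\psi,\lambda)\colon V(G)\to\FF_2^s\times\FF_2^b$ under which each edge $uv$
is of one of two kinds. It is \emph{horizontal} if $\lambda(u)=\lambda(v)$
and $\psi(u)+\psi(v)$ is odd. It is \emph{vertical} if $\psi(u)=\psi(v)$ and
$\lambda(u)+\lambda(v)$ is a unit vector.
\end{definition}

\begin{lemma}\label{lem:slots}
Let $G$ be a forest of rooted trees with an admissible labeling. There is a
map $a\colon V(G)\to\FF_2^d$, vanishing on the roots, with the following
property. For each component $R$ with root $z$ and each
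$x\in\pi^{-1}(\psi(z))$, the map
\[
v\mapsto(x+a(v),\lambda(v))
\]
is an embedding of $R$ in $Q_{d+b}$ that sends $v$ into
$\pi^{-1}(\psi(v))\times\{\lambda(v)\}$. The images of these embeddings, over
all $R$ and $x$, are pairwise disjoint.
\end{lemma}
\begin{proof}
Give each horizontal edge $uv$ a unit vector whose image under $\pi$ is the
canonical color $\psi(u)+\psi(v)$. Let $a(v)$ be the sum of these unit vectors
along the path from $z$ to $v$. The displayed map preserves adjacency, and
telescoping gives $\pi(x+a(v))=\psi(v)$. Since the labeling is injective, the
point $(x+a(v),\lambda(v))$ determines $v$, and hence it also determines $x$.
\end{proof}

We call this embedding the \emph{slot} for $R$ at $x$. Layer $0$ will be
reserved mostly for the skeleton, so each small tree must move almost all of
its vertices to another layer. Two siblings cannot leave their parent along
the same coordinate, so we move the larger subtrees first.

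\begin{lemma}\label{lem:layers}
Given $b$ and $\zeta>0$, there is a constant $C_1$ with the following
property. Let $R$ be a $3$-ary tree with root $z$, let $z'\in V(R)$, and let
$y\in\FF_2^b$. There is a map $\lambda\colon V(R)\to\FF_2^b$ with
$\lambda(z)=\lambda(z')=0$ such that
\begin{enumerate}
\item[(a)] the ends of each edge have equal or adjacent values, the edge being
called vertical in the latter case;
\item[(b)] $\lambda$ is injective on each component formed by vertical edges;
\item[(c)] all but at most $\zeta|V(R)|+C_1$ vertices are \emph{plain},
meaning that they have value $y$ and lie on no vertical edge.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $y_0,\dots,y_c$ be a shortest path from $0$ to $y$ in $Q_b$, so $c\le b$.
We give each vertex a height in $\{0,\dots,c\}$ and set $\lambda(v)=y_i$ when
$v$ has height $i$.

Call the path $z_0,\dots,z_\ell$ from $z$ to $z'$ the \emph{spine}. If
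$\ell\le2c$, give all its vertices height $0$. Otherwise, give $z_i$ height
$\min\{i,\ell-i,c\}$. A vertex off the spine whose parent is on the spine
takes the height of its parent. For each nonleaf $v$ off the spine, designate
one child with the most descendants as \emph{heavy}. The children of $v$ take
the height of $v$, except that the heavy child is higher by $1$ when the
height of $v$ is less than $c$. The vertical edges form disjoint paths on
which the height is strictly monotone, which proves (a) and (b).

At most $2b+2$ spine vertices are not plain. All other vertices that are not
plain lie in the at most $3(2b+2)$ subtrees hanging from these vertices.
Let $R'$ be such a subtree. A vertex of $R'$ is plain if the path to it from
the root of $R'$ takes more than $b$ steps to heavy children.

There are at most $(j+1)^b$ patterns of $j$ steps with at most $b$ heavy
steps. The children of a vertex other than the heavy one together carry at
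most $2/3$ of its descendants. Hence the subtrees reached by any one such
pattern have total size at most $(2/3)^{j-b}|V(R')|$. It follows that at most
$3^j+(j+1)^b(2/3)^{j-b}|V(R')|$ vertices of $R'$ are not plain. Choose $j$
with $(j+1)^b(2/3)^{j-b}\le\zeta$, and sum over $R'$.
\end{proof}

\section{A random labeling}\label{sec:random}

In this section and the next, $t\ge3$ is fixed and $d$ is large. We first
describe the increments of our random walk.

\begin{definition}\label{def:scheme}
A \emph{scheme} for $t$ consists of the following data. There are two
constants, an even integer $B\ge4$ and a real number $\tau>t$. Put
\[
P=B+6,\qquad q=\CL{2\lg d},\qquad L=Bq.
\]
For each large $d$ there are an integer $m$ with $L+q\le m\le d$ and a
probability distribution $\nu$ on $\FF_2^m$ that is invariant under permuting
coordinates. We require that $\nu$ be supported on even vectors with weight
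between $q$ and $L$, and that its largest point probability $\theta$ satisfy
$\theta\le\tau^{-Pq}$. With $h_0=\FL{(d-1)/(m-1)}$, the \emph{density} of the
scheme is
\[
\rho=\min\bigl\{\theta^{h_0},\ (\theta2^{m-1})^{h_0+1}2^{1-d}\bigr\}.
\]
\end{definition}

\begin{lemma}\label{lem:schemes}
For $t=3$ there is a scheme with $P=66$ and $\rho\le(1+o(1))2^{1-d}$.
For $t\ge4$ and $0<\alpha<\alpha_t$ there is a scheme with
$\rho\le2^{-(H(\alpha)-o(1))d}$.
\end{lemma}
\begin{proof}
For $t=3$, let $B=60$, $\tau=3.1$, and $m=110q$. Let $\nu$ be uniform on the
even vectors with weight between $50q$ and $60q$. By Hoeffding's inequality,
the fraction of $\FF_2^m$ with weight outside this range is at most
$2\exp(-5q/11)=O(d^{-1.3})$. Thus $\theta2^{m-1}=1+O(d^{-1.3})$. This gives
the bound on $\rho$, since $h_0+1\le d$. It also gives
$\theta\le\tau^{-Pq}$, since $66\lg3.1<108$.

For $t\ge4$ we have $H(\alpha)/\alpha>\lg t$, so we can choose $\tau>t$ and
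an even $B\ge4$ with $BH(\alpha)/\alpha>(B+6)\lg\tau$. Let $m=\CL{L/\alpha}$,
and let $\nu$ be uniform on the vectors of weight $L$. Now
$\theta=2^{-(H(\alpha)+o(1))m}\le\tau^{-Pq}$. Since $h_0m=(1+o(1))d$, the
bound follows from $\rho\le\theta^{h_0}$.
\end{proof}

Fix a scheme. Reading coordinates modulo $d$, let
$I_i=\{i(m-1),\dots,(i+1)(m-1)\}$ for $i\ge0$. Let $\nu_i$ be the copy of
$\nu$ on the vectors of $\FF_2^d$ supported in $I_i$.

\begin{lemma}\label{lem:sum}
Take independent vectors with distributions $\nu_i,\dots,\nu_{i+h-1}$. Their
sum takes any given value with probability at most $\max\{\rho,\theta^h\}$.
\end{lemma}
\begin{proof}
Let $E_i$ be the space of even vectors supported in $I_i$. It has as a basis
the vectors $\be_c+\be_{c+1}$ with $i(m-1)\le c<(i+1)(m-1)$. Any $d-1$
cyclically consecutive vectors of this form are a basis for the even vectors
of $\FF_2^d$. For $h\le h_0$ the sum $E_i+\dots+E_{i+h-1}$ is therefore
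direct, and the probability is at most $\theta^h$.

Suppose $h>h_0$. Adding an independent summand does not increase the largest
point probability, so the bound $\theta^{h_0}$ holds. Also, independent
uniform elements of $h_0+1$ consecutive spaces $E_j$ sum to a uniform even
vector. Each $\nu_j$ is pointwise at most $\theta2^{m-1}$ times the uniform
distribution on $E_j$, which gives the other term in the definition of $\rho$.
\end{proof}

When a small tree is cut out of $T$, it may have two neighbors in the rest of
$T$. We record their required relative position by a special edge.

\begin{definition}
A \emph{skeleton} is a $t$-ary tree $S$ whose edges are \emph{ordinary edges}
and \emph{jumps}, each jump carrying a nonzero vector of $\FF_2^d$. The
\emph{level} $\lev(v)$ is the number of ordinary edges between $v$ and the
root. We require that no two jumps share a vertex, that each jump join a
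vertex to its only child, and that the common level of its ends be a positive
multiple of $P$.
\end{definition}

Contracting the jumps leaves a $t$-ary tree. Thus a vertex has at most two
ancestors in each level and at most $2t^j$ descendants $j$ levels below it.

The level of an ordinary edge is that of its lower end. According to its level
modulo $P$, an ordinary edge is
\[
\text{\emph{spreading} }(2,\dots,B+1),\qquad
\text{\emph{canceling} }(B+3,B+4,B+5),\qquad
\text{or \emph{free} }(0,1,B+2).
\]
A \emph{block} is a component left when the free edges are deleted. Each block
is a single vertex, a single jump, a tree of spreading edges, or a tree of
canceling edges. It has at most $b_0=t^{B+1}$ vertices. The root forms a block
by itself.

We need several constants, all depending only on $t$, $B$, and $\tau$. Choose
$\sigma\in(0,1)$ such that $\tau_0=\tau^{1-\sigma}$ exceeds $t$. Let
$C=6P\lg\tau$, so that $\tau^{2Pq}\le d^C$. Choose an even integer $k$ with
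$\sigma k/2\ge C+4$, and let $r=k+t+t^2+t^3$.

\begin{construction}[Spreading edges]\label{con:spread}
\emph{Epoch $i$} consists of levels $iPq+1$ through $(i+1)Pq$. It contains
$L$ levels of spreading edges. Each vertex $a$ at level $iPq+1$ is an
\emph{epoch root}. Independently for each such $a$, we color the spreading
edges of epoch $i$ below $a$ as follows.

Choose $\omega$ distributed as the weight of a sample from $\nu$. Call the
edges in the first $(L+\omega)/2$ spreading levels \emph{rising} and those in
the other spreading levels \emph{falling}. Let $y(v)$ be the sum of $\be_c$
over the colors $c$ of the spreading edges between $a$ and $v$. Treat the
blocks of spreading edges from the top down. In a block with top vertex $w$,
choose uniformly an assignment of distinct colors from $I_i$ to the edges such
that falling edges receive colors in the support of $y(w)$ and rising edges
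receive colors outside it.

The weight of $y$ grows by $1$ across each rising edge and drops by $1$ across
each falling edge. Thus $y(w)$ has at least $m-L\ge q$ zeros in $I_i$. If the
block has a falling edge, then $y(w)$ has weight at least $\omega-B\ge q-B$.
Hence the required assignments exist for large $d$.

If $v$ is a descendant of $a$ at level $(i+1)Pq$, then $y(v)$ has weight
$\omega$. The procedure is symmetric in the elements of $I_i$, so $y(v)$ has
distribution $\nu_i$. For $v\in V(S)$, let $g(v)$ be the sum of $\be_c$ over
the colors of all spreading edges between the root of $S$ and $v$.
\end{construction}

\begin{construction}[Free and canceling edges]\label{con:tokens}
We deterministically give each vertex $v$ a list $\Lambda(v)$ of
\emph{tokens}, ordered by age. The root has $r-2$ initial tokens. Passing down
a free edge appends that edge to the list as its newest token. Spreading edges
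and jumps leave the list unchanged. In a block of canceling edges with top
vertex $w$, assign to the edges distinct tokens from among the $r-k$ oldest in
$\Lambda(w)$. Passing down a canceling edge deletes its token.

In each period of $P$ levels, three tokens are added and three are deleted.
Thus $|\Lambda(v)|\le r$ always, with equality at the top of each canceling
block. Such a block has at most $r-k$ edges, so the assignment is possible.
The newest $k$ tokens are not deleted in that block. Consequently, the last
$k$ free edges above $v$ (or all of them, if there are fewer) lie in
$\Lambda(v)$.

Give the initial tokens fixed distinct colors, and fix $x_0\in\FF_2^d$. Let
$J(v)$ be the sum of the vectors on the jumps above $v$. Any choice of colors
$c(e)\in\{1,\dots,d\}$ for the free edges defines the labeling
\begin{equation}\label{eq:f}
f(v)=x_0+J(v)+g(v)+\sum_{e\in\Lambda(v)}\be_{c(e)}.
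\end{equation}
The labels at the ends of an ordinary edge are adjacent in $Q_d$, and the
labels at the ends of a jump differ by its vector.
\end{construction}

Let $\PP_0$ denote probability when the free edges are colored uniformly,
independently of each other and of $g$. Put $\kappa_j=1$ for $j<Pk$ and
$\kappa_j=d^{-1}\tau_0^{-j}$ for $j\ge Pk$.

\begin{lemma}\label{lem:one}
Let $w$ be an ancestor of $v$, and let $j=\lev(v)-\lev(w)$. Condition on all
random choices except those of the epoch roots and free edges that lie below
$w$ on the path from $w$ to $v$. For any $X\subseteq\FF_2^d$ with
$|X|\le d^2$, the conditional $\PP_0$-probability that $f(v)\in X$ is at most
$\rho|X|+\kappa_j$.
\end{lemma}
\begin{proof}
We may assume $j\ge Pk$. The path runs through $h\ge j/(Pq)-2$ consecutive
complete epochs whose roots are strictly below $w$. By Lemma~\ref{lem:sum},
each value of $f(v)$ has conditional probability at most
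$\rho+\theta^h\le\rho+d^C\tau^{-j}$.

The last $k$ free edges above $v$ also lie on the path, and they contribute
$k$ independent uniform unit vectors to \eqref{eq:f}. Since $k$ is even, the
distribution of their sum has nonnegative Fourier coefficients, so its most
likely value is $0$. For the sum to be $0$ the vectors must be equal in pairs,
which has probability at most $(k/d)^{k/2}$. Each value of $f(v)$ therefore
has conditional probability at most $\rho$ plus
\[
\min\{d^C\tau^{-j},(k/d)^{k/2}\}
\le(d^C\tau^{-j})^{1-\sigma}(k/d)^{\sigma k/2}\le d^{-3}\tau_0^{-j}.
\]
Now sum over $X$.
\end{proof}

Order $V(S)$ by level, breaking ties arbitrarily. For $u<v$, let $j(u,v)$ be
$\lev(v)$ minus the level of the lowest common ancestor of $u$ and $v$. Call a
set \emph{scattered} if $j(u,v)\ge Pk$ for all $u<v$ in it. Vertices with
$j(u,v)<Pk$ are within distance $4Pk$ in $S$. Greedy coloring therefore
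partitions $V(S)$ into $\chi$ scattered sets, where $\chi$ depends only on
$t$, $B$, and $\tau$.

The next lemma shows that a scattered set behaves almost as if its labels were
independent. The proof is a tree bound of the kind used in cluster expansions.

\begin{lemma}\label{lem:moment}
There is a constant $C_0$ such that for fixed $\gamma'>\gamma>0$ and large
$d$, every scattered set $U$ and every $X\subseteq\FF_2^d$ with $|X|\le d^2$
satisfy
\[
\sum_{A\subseteq U}\gamma^{|A|}\,\PP_0\bigl(f(A)\subseteq X\bigr)
\le\exp\bigl(\gamma'(\rho|U||X|+C_0)\bigr).
\]
\end{lemma}
\begin{proof}
Let $\mu_v=\rho|X|+\kappa_{\lev(v)}$. Since $\sum_j2t^j\kappa_j$ is bounded
by a constant $C_0$, we have $\sum_{v\in U}\mu_v\le\rho|U||X|+C_0$.

Consider the members $v$ of a set $A\subseteq U$ in order. Apply
Lemma~\ref{lem:one} with $w$ the lowest ancestor that $v$ shares with an
earlier member of $A$, or with $w$ the root if $v$ is first. The labels of the
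earlier members are determined by the choices on which that lemma conditions.
Hence
\begin{equation}\label{eq:product}
\PP_0\bigl(f(A)\subseteq X\bigr)\le
\prod_{v\in A}\Bigl(\mu_v+\sum_{u\in A,\ u<v}\kappa_{j(u,v)}\Bigr).
\end{equation}

Fix $u$ and $j$. If $v>u$ and $j(u,v)=j$, then the common ancestor is at most
$j$ levels above $u$. There are thus at most $2(j+1)\cdot2t^j$ such vertices
$v$. Because $U$ is scattered and $\tau_0>t$, for $u\in U$ we obtain
\begin{equation}\label{eq:links}
\sum_{v\in U,\ v>u}\kappa_{j(u,v)}=O(1/d).
\end{equation}

Expanding \eqref{eq:product} gives one term for each rooted forest on $A$ in
which parents precede children. Give a tree of this kind the weight obtained
by multiplying $\gamma$ for each vertex and $\kappa_{j(u,v)}$ for each edge
$uv$. Let $\Theta_u$ be the total weight of such trees on subsets of $U$ with
root $u$. By downward induction in the ordering and \eqref{eq:links},
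\[
\Theta_u\le\gamma\prod_{v\in U,\ v>u}\bigl(1+\kappa_{j(u,v)}\Theta_v\bigr)
\le\gamma\exp\bigl(O(\gamma'/d)\bigr)\le\gamma'.
\]
The sum in the statement is at most $\prod_{u\in U}(1+\mu_u\Theta_u)$, which
is at most $\exp(\gamma'\sum_{u\in U}\mu_u)$.
\end{proof}

\section{Embedding skeletons}\label{sec:skeleton}

We now use the free edges to make the labeling injective. It will be important
that $\delta$ in the next theorem does not depend on $K$ or $\eta$.

\begin{theorem}\label{thm:skeleton}
Fix a scheme and $\eps\in(0,1)$. There exists $\delta>0$ such that the
following holds for all fixed $K$ and $\eta>0$ when $d$ is large. Let $S$ be a
skeleton with $\rho|V(S)|\le\delta$, and let $U_1,\dots,U_K\subseteq V(S)$.
Let $F\subseteq\FF_2^d$ satisfy $|F\cap N(x)|\le\delta d$ for all $x$. Then
there is an injective map $f\colon V(S)\to\FF_2^d\setminus F$ such that
\begin{enumerate}
\item[(a)] the root is sent to an even vector, ordinary edges are sent to
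edges of $Q_d$, and the images of the ends of each jump differ by its vector;
\item[(b)] for each $i$, every vertex of $Q_d$ has fewer than $\sqrt d$
neighbors $y$ that are \emph{overloaded} for $U_i$, meaning that
\[
|N(y)\cap f(U_i)|>(1+\eps)\rho|U_i|d+\eta d.
\]
\end{enumerate}
\end{theorem}
\begin{proof}
Choose $\beta\in(0,1/(3b_0))$ with $(1-3b_0\beta)^{-r}<1+\eps/2$. Define
$\gamma_0$ by $(1+\gamma_0)^{\beta/\chi}=8$, and choose
$\delta\in(0,\beta]$ with $\exp(2\gamma_0\delta)\le2$.

\smallskip\noindent\emph{The process.}
Some even vector lies outside $F$; choose $x_0$ so that \eqref{eq:f} places
the root there. Sample $g$. Then treat the free edges in a fixed order of
nondecreasing level, stopping if some set $N(x)$ contains more than $\beta d$
of the points placed so far.

When we reach a free edge $e$, let $Z$ be the block immediately below it. For
$v\in V(Z)$, the list $\Lambda(v)$ contains $e$, and its other tokens already
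have colors. Hence $f(v)=x_v+\be_{c(e)}$ for a known vector $x_v$. Forbid a
color $c$ if it is used by a token in the list at the upper end of $e$. Also
forbid $c$ if, for some $v\in V(Z)$, the point $x_v+\be_c$ lies in $F$ or is
already occupied. At most $r+b_0(\delta+\beta)d\le3b_0\beta d$ colors are
forbidden. Choose $c(e)$ uniformly from the others, and place $Z$ according to
\eqref{eq:f}.

The tokens in any one list receive distinct colors. Thus the edges of a
canceling block have distinct colors, as do those of a spreading block. Jumps
carry nonzero vectors, so $f$ is injective on every block. If the process
never stops, then it produces an injective map that avoids $F$ and
satisfies~(a).

\smallskip\noindent\emph{Comparison with $\PP_0$.}
Fix $A\subseteq V(S)$ and condition on $g$. The lists of the vertices in $A$
contain at most $r|A|$ free edges, and the colors of these edges determine $f$
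on $A$. Whatever the earlier history, a free edge receives a specified color
with probability at most $(1-3b_0\beta)^{-1}/d$. Sum over the colorings of
these edges for which \eqref{eq:f} sends $A$ into a set $X$, and then average
over $g$. This gives
\[
\PP(\text{all of $A$ is placed in $X$})\le
(1-3b_0\beta)^{-r|A|}\,\PP_0\bigl(f(A)\subseteq X\bigr).
\]
Let $Y(U,X)$ be the number of vertices of $U$ that the process places in $X$.
Expand $(1+\gamma)^{Y(U,X)}$ as a sum over subsets of $U$ and apply
Lemma~\ref{lem:moment}. For fixed $\gamma>0$, scattered $U$, and $|X|\le d^2$,
we obtain
\begin{equation}\label{eq:mgf}
\EE(1+\gamma)^{Y(U,X)}\le
\exp\bigl((1+\eps/2)\gamma(\rho|U||X|+C_0)\bigr).
\end{equation}

\smallskip\noindent\emph{The process finishes.}
Fix a partition of $V(S)$ into $\chi$ scattered sets. If the process stops,
then $Y(U,N(x))>\beta d/\chi$ for some part $U$ and some $x$. By
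\eqref{eq:mgf} with $\gamma=\gamma_0$ and Markov's inequality, this has
probability at most
\[
\chi2^d\cdot\exp\bigl(2\gamma_0(\delta d+C_0)\bigr)\cdot8^{-d}=O(2^{-d}).
\]

\smallskip\noindent\emph{Overloaded vertices.}
Choose $\gamma_1>0$ with $(1+\eps/2)\gamma_1\le(1+\eps)\ln(1+\gamma_1)$, and
let $\ell=\CL{\sqrt d}$. Given $\ell$ distinct neighbors $y_1,\dots,y_\ell$ of
one vertex, let $X=\bigcup_jN(y_j)$, so $|X|\le\ell d\le d^2$. Let $U$ be the
intersection of some $U_i$ with one of the $\chi$ parts. By \eqref{eq:mgf},
\[
\PP\Bigl(Y(U,X)>(1+\eps)\rho|U|\ell d+\frac{\eta\ell d}{2\chi}\Bigr)
=O\bigl((1+\gamma_1)^{-\eta\ell d/(2\chi)}\bigr)=\exp(-\Omega(d^{3/2})).
\]
There are at most $K\chi4^d$ choices of $U$ and $X$. Hence some outcome of the
process finishes and avoids all these events. Distinct vertices of $Q_d$ have
at most two common neighbors, so in this outcome
\[
\sum_{j=1}^\ell|N(y_j)\cap f(U_i)|\le|X\cap f(U_i)|+\ell^2
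\le\ell\bigl((1+\eps)\rho|U_i|d+\eta d\bigr).
\]
Thus $y_1,\dots,y_\ell$ are not all overloaded for $U_i$, which proves (b).
\end{proof}

For Theorem~\ref{alldeg}, the whole tree can serve as the skeleton.

\begin{proof}[Proof of Theorem~\ref{alldeg}]
Fix $\alpha\in(0,\alpha_t)$ and use the second scheme in
Lemma~\ref{lem:schemes}. An $n$-vertex $t$-ary tree is a skeleton without
jumps. By Theorem~\ref{thm:skeleton} with $F=\varnothing$, it embeds in $Q_d$
when $d$ is large and $\rho n\le\delta$. This holds for some
$d=(1+o(1))\lg n/H(\alpha)$. Letting $\alpha$ tend to $\alpha_t$ gives the
upper bound.

For the lower bound, take the largest complete $t$-ary tree with at most $n$
vertices, and attach a path at a leaf to reach $n$ vertices. The height $h$ of
the complete tree satisfies $h\lg t=\lg n-O(1)$. If it embeds in $Q_d$, then
$d\ge h\lg t\ge2h$, and its leaves lie in a Hamming ball of radius $h$. Hence
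\[
t^h\le\sum_{i\le h}\binom di\le2^{dH(h/d)}.
\]
This forces $h/d\le\alpha_t$, so $d\ge h/\alpha_t=h\lg t/H(\alpha_t)$.
\end{proof}

\section{Nearly spanning trees}\label{sec:spanning}

From now on $t=3$, and we use the first scheme in Lemma~\ref{lem:schemes}, so
$P=66$. Let $S$ be a set of vertices of a $3$-ary tree $T$ that contains the
root. The components of $T-S$ are \emph{pieces}. The \emph{anchor} of a piece
is the parent of its top vertex. An \emph{exit} of a piece is a vertex of $S$
whose parent lies in the piece.

\begin{lemma}\label{lem:decomp}
For every $n$-vertex $3$-ary tree $T$ and positive integer $M$, there is a set
$S$ containing the root, with $|S|\le136(n/M+1)$, such that
\begin{enumerate}
\item[(a)] each piece has at most $M$ vertices and at most one exit, and the
parent of an exit is not the top vertex of its piece;
\item[(b)] $T[S]$ becomes a skeleton when, for each piece with an exit, we add
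a jump from its anchor to its exit carrying any nonzero vector.
\end{enumerate}
\end{lemma}
\begin{proof}
Repeatedly select a lowest vertex with more than $M$ remaining descendants,
and discard those descendants. Together with the root, the selected vertices
form a set of size at most $n/M+1$ whose deletion from $T$ leaves components
with at most $M$ vertices. Let $S_1$ be the closure of this set under taking
lowest common ancestors; it has size at most $2(n/M+1)$. A component of
$T-S_1$ has at most one exit, since the lowest common ancestor of two exits
would lie in the component.

For each $w\in S_1$ other than the root, let $v_0,\dots,v_\ell=w$ be the path
to $w$ from its nearest proper ancestor in $S_1$. These paths are internally
disjoint. Starting with $S=S_1$, treat them from the top down, so that
$\lev(v_0)$ is known when the path is reached. If $\ell\le P+2$, add all
vertices of the path to $S$. Otherwise, choose $i\in\{1,\dots,P\}$ such that
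$P$ divides $\lev(v_0)+i$, and add $v_1,\dots,v_i$.

In the second case there is a jump from $v_i$ to $w$. Its piece has top vertex
$v_{i+1}$, which differs from $v_{\ell-1}$. The vertex $v_i$ has no other
child in the skeleton, and the edge above it is ordinary. This proves (a) and
(b). Each path adds at most $P+1$ vertices, so $|S|\le(P+2)|S_1|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
After renaming $\eps$, we may assume that $\eps\le1/10$ and that each partite
set of $T$ has size at most $(1-5\eps)2^{D-1}$. Root $T$ at a leaf. The
\emph{parity} of a vertex of $T$ is the parity of its depth.

Take $\delta$ from Theorem~\ref{thm:skeleton}, decreased if necessary so that
$\delta\le\eps$. Choose $b$ with $2^{-b}\le\eps$, let
$\zeta=\delta/(18\cdot2^b)$, and take $C_1$ from Lemma~\ref{lem:layers}. Put
$d=D-b$. Choose a constant $M$ so large that, for large $D$, the set $S$ from
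Lemma~\ref{lem:decomp} satisfies
\[
\rho|S|\le\delta\qquad\text{and}\qquad3C_1|S|\le\zeta2^D.
\]

\smallskip\noindent\emph{Sorting the pieces.}
In each piece, let $z$ be the top vertex. Let $z'$ be the parent of the exit,
or let $z'=z$ if there is no exit. Number the children of each vertex of $T$.
The \emph{shape} of a piece records its isomorphism class with $z$ and $z'$
marked, the parity of $z$, and the number of $z$ as a child of the anchor.
Distinct pieces of the same shape have distinct anchors.

Assign to each piece a \emph{target} in $\FF_2^b\setminus\{0\}$, distributing
the pieces of each shape as evenly as possible. The \emph{type} of a piece is
its shape together with its target. The number $W$ of possible types depends
only on $M$ and $b$. For each type, fix a map $\lambda$ as in
Lemma~\ref{lem:layers}, with $y$ the target.

There are at most $3|S|$ pieces, so at most $2\zeta2^D$ of their vertices are
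not plain. The number of vertices of a given parity in pieces with a given
target is at most
\begin{equation}\label{eq:target}
\frac{(1-5\eps)2^{D-1}}{2^b-1}+WM\le(1-4\eps)2^{d-1}+WM.
\end{equation}

Choose a constant $N=2^{s-1}$ with $WM\le\zeta N$, and fix $\pi$ as in
Section~\ref{sec:cosets}. Let
\[
n_0=\FL{(1-3\eps)2^{d-1}/N}\ge2^{d-2}/N.
\]
Divide the pieces of each type into \emph{groups} of size $n_0$, allowing one
smaller group per type. Let $G$ be the forest consisting of one representative
from each group. The representatives of the smaller groups have at most
$WM\le\zeta N$ vertices in total. Hence the number of vertices of $G$ that are
not plain is at most
\[
2\zeta2^D/n_0+\zeta N\le9\zeta2^bN=\delta N/2.
\]
Similarly, \eqref{eq:target} shows for large $d$ that $G$ has at most
$(1-\eps)N+\zeta N\le(1-\eps/2)N$ plain vertices with any given target and
parity.

\smallskip\noindent\emph{Preparing the slots.}
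We extend $\lambda$ to an admissible labeling of $G$ in which the vector
$(\psi(v),\lambda(v))$ has the parity of $v$. This prescribes the parity of
$\psi(v)$, and the prescription agrees at the two ends of a vertical edge.

The vertical edges divide the vertices that are not plain into at most
$\delta N/2$ components, some of them single vertices. Give these components
distinct values of $\psi$ with the prescribed parities. By
Lemma~\ref{lem:layers}(b), the labels assigned so far are distinct. In each
layer, at least $(1-\delta/2)N\ge(1-\eps/2)N$ labels of each parity remain, so
we can give the plain vertices distinct unused labels. By the parity
condition, every edge that is not vertical is horizontal.

Lemma~\ref{lem:slots} now provides the map $a$ and the slots. Let $F$ be the
union of the cosets $\pi^{-1}(\psi(v))$ over the vertices $v$ of $G$ with
$\lambda(v)=0$. Every point of a slot in layer $0$ lies in $F\times\{0\}$.
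No vertex with $\lambda(v)=0$ is plain, so \eqref{eq:cosetdeg} yields
\[
|F\cap N(x)|\le(\delta N/2)\CL{d/N}\le\delta d\qquad\text{for all }x.
\]

\smallskip\noindent\emph{Placing the skeleton.}
For each piece with an exit, let its jump carry the vector $a(z')$ computed in
the representative of its group. The vertices $z$ and $z'$ are distinct and
both lie in layer $0$, so $\pi(a(z'))=\psi(z)+\psi(z')\ne0$. Thus $a(z')$ is
nonzero. Its parity is that of the distance from $z$ to $z'$, and hence that
of the distance in $T$ from the anchor to the exit.

Let $U_i$ be the set of anchors of the pieces in the $i$th group. The number
of groups is at most $|V(G)|\le2^{s+b}$, a constant. Apply
Theorem~\ref{thm:skeleton} with $\eta=\eps/(2N)$ to obtain
$f\colon S\to\FF_2^d\setminus F$. By part (a) of that theorem and the parity
of the jumps, $f(v)$ has the parity of $v$ for every $v\in S$.

\smallskip\noindent\emph{Matching pieces to slots.}
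Fix a group $i$. Let $z$ be the top vertex of its representative, and let
$X_i$ be the set of vectors in $\pi^{-1}(\psi(z))$ that are not overloaded for
$U_i$. Since $|U_i|\le n_0$, the number of neighbors in $f(U_i)$ of a vector
in $X_i$ is at most
\[
(1+\eps)\rho n_0d+\eta d
\le\bigl((1+\eps)(1-3\eps)+\eps/2+o(1)\bigr)\frac dN\le(1-\eps)\frac dN.
\]
On the other hand, each vector in $f(U_i)$ has parity opposite to that of
$\psi(z)$. By \eqref{eq:cosetdeg} and Theorem~\ref{thm:skeleton}(b), it has at
least $\FL{d/N}-\sqrt d\ge(1-\eps)d/N$ neighbors in $X_i$. Counting edges
verifies Hall's condition, so there is a matching of $f(U_i)$ into $X_i$.

Send each $v\in S$ to $(f(v),0)$. If a piece in group $i$ has anchor $v$, and
$f(v)$ is matched to $x\in X_i$, then embed the piece in the slot at $x$ for
the representative of the group. Different pieces use different slots, and
these are disjoint. They also miss the image of $S$, because $f$ avoids $F$.
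The resulting map is therefore injective.

Edges within $S$ and edges within pieces are sent to edges of $Q_D$. The edge
from an anchor $v$ to the top of its piece is sent to the matching edge
joining $(f(v),0)$ and $(x,0)$. If the piece has an exit, then the exit is
sent to $(f(v)+a(z'),0)$ and its parent to $(x+a(z'),0)$. This pair is a
translate of the matching edge, so it is also an edge. We have embedded $T$
in $Q_D$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bez}
S.~L. Bezrukov, Embedding complete trees into the hypercube,
\emph{Discrete Appl. Math.} 110 (2001), 101--119.

\bibitem{BC}
S.~N. Bhatt and J.-Y. Cai, Taking random walks to grow trees in hypercubes,
\emph{J. ACM} 40 (1993), 741--764.

\bibitem{BCLR}
S.~N. Bhatt, F.~R.~K. Chung, F.~T. Leighton, and A.~L. Rosenberg,
Efficient embeddings of trees in hypercubes,
\emph{SIAM J. Comput.} 21 (1992), 151--162.

\bibitem{BI}
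S.~N. Bhatt and I.~C.~F. Ipsen, How to embed trees in hypercubes,
Research Report YALEU/DCS/RR-443, Yale University, 1985.

\bibitem{BNW}
P. Bradshaw, S. Norin, and D.~B. West, Strong parity edge-colorings of graphs,
arXiv preprint, November 2024.

\bibitem{BMWW}
D.~P. Bunde, K. Milans, D.~B. West, and H. Wu,
Parity and strong parity edge-coloring of graphs,
\emph{Congr. Numer.} 187 (2007), 193--213.

\bibitem{Hav}
I. Havel, On Hamiltonian circuits and spanning trees of hypercubes,
\emph{\v Casopis P\v est. Mat.} 109 (1984), 135--152.

\bibitem{HL}
I. Havel and P. Liebl, One-legged caterpillars span hypercubes,
\emph{J. Graph Theory} 10 (1986), 69--77.

\bibitem{HM}
I. Havel and J. Mor\'avek, $B$-valuations of graphs,
\emph{Czechoslovak Math. J.} 22 (1972), 338--351.

\bibitem{LNRS}
F.~T. Leighton, M.~J. Newman, A.~G. Ranade, and E.~J. Schwabe,
Dynamic tree embeddings in butterflies and hypercubes,
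\emph{SIAM J. Comput.} 21 (1992), 639--654.

\bibitem{MS}
B. Monien and I.~H. Sudborough, Simulating binary trees on hypercubes,
in \emph{VLSI Algorithms and Architectures}, Lecture Notes in Comput. Sci. 319,
Springer, 1988, 170--180.

\bibitem{Wag}
A.~S. Wagner, Embedding arbitrary binary trees in a hypercube,
\emph{J. Parallel Distrib. Comput.} 7 (1989), 503--520.

\end{thebibliography}

\end{document}
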